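\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Bounded mean curvature at a singular time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a closed immersed hypersurface of $\R^{n+1}$ move by mean curvature on a maximal time interval $[0,T)$. As for the Ricci flow, the time derivative of the metric is known to be unbounded as $t\to T$. It has been conjectured that in low dimensions its trace $-2H^2$ is unbounded too. We show that this is false in every dimension $n\ge2$. In particular, an immersed sphere in $\R^3$ can become singular while its mean curvature stays bounded.
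\end{abstract}

\section{Introduction}

Hamilton proved in \cite{Ha} that a Ricci flow on a closed manifold continues for as long as its curvature tensor is bounded. \v{S}e\v{s}um showed in \cite{Se} that it is enough to bound the Ricci tensor, that is, the velocity $\partial_tg$ of the metric. This led to the question whether a bound on the trace of $\partial_tg$ is enough. For the Ricci flow the trace is a multiple of the scalar curvature. According to two recent preprints, the answer is yes in dimension four \cite{OA1} and no in high dimensions \cite{OA2}.

The same question has been asked about the mean curvature flow of a closed immersed hypersurface $M^n\to\R^{n+1}$. This flow has a finite maximal time $T$, at which the second fundamental form $A$ blows up (Huisken, \cite{Hu}). The velocity of the metric is $-2HA$, and Cooper proved in \cite{Co} that it is unbounded, in analogy with \cite{Se}. Its trace is $-2H^2$. The conjecture that $H$ is unbounded as well, at least in low dimensions, was studied by Le and \v{S}e\v{s}um \cite{LeS}, who proved it for type I singularities. Lin and \v{S}e\v{s}um \cite{LinS} proved it for immersions whose traceless second fundamental form is small in $L^2$. For embedded surfaces there is a complete answer.

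\begin{theorem}[Li and Wang, \cite{LW}]\label{thm-LW}
The mean curvature flow of a closed embedded surface in $\R^3$ has unbounded mean curvature at its first singular time.
\end{theorem}

For $n\ge7$, Stolarski \cite{St} showed that some of the solutions of Vel\'azquez \cite{Ve} become singular with bounded $H$, and Liu \cite{Liu} gave closed examples. These are built on stable minimal cones, which do not exist in lower dimensions. As far as we know, no example has been found for $2\le n\le6$. Our main result gives examples in all these dimensions.

\begin{theorem}\label{thm-main}
Let $\Sigma$ be a closed oriented surface of any genus. Put $M=\Sigma$ if $n=2$ and $M=\Sigma\times S^{n-2}$ if $n\ge3$. For every $\eta>0$ there is a smooth immersion $M\to\R^{n+1}$ whose mean curvature flow has maximal existence time $T\le1$ and satisfies $|H|\le\eta$ on $M\times[0,T)$.
\end{theorem}

Thus the conjecture fails for immersed hypersurfaces in every dimension $n\ge2$, and Theorem \ref{thm-LW} is false without embeddedness. Our hypersurfaces have self-intersections. We do not settle the embedded case for $3\le n\le6$.

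The examples contain a very small Enneper surface. From far away it looks like a triple plane with a branch point, and the height over that plane nearly solves the heat equation on a cone of angle $6\pi$. The size of the Enneper surface is governed by the coefficient of $r^{2/3}\cos(2\theta/3)$ in the height. The heat equation can change the sign of this coefficient, but a smooth flow with small $H$ cannot.

The proof uses the spinor representation of surfaces \cite{KS} to control the geometry at all scales, and Simon's method of proving Schauder estimates by blow up \cite{Si} to control $H$. Enneper's surface has one unstable mode, which we remove by shooting. Matching a small minimal surface to a solution of a linear equation on a cone, and shooting away the unstable modes, are ideas that go back to \cite{Ve}.

\section{Background}

We write points of $\R^3=\C\times\R$ as $(w,h)$. Let $\Gamma$ be the group generated by the reflections $(w,h)\mapsto(\bar w,h)$ and $(w,h)\mapsto(-\bar w,h)$. These act on $\C$ by $z\mapsto\bar z$ and $z\mapsto-\bar z$.

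Let $F=(w,h):\Sigma\to\R^3$ be an immersion with unit normal $\nu$ and mean curvature $H_\Sigma=\langle\Delta F,\nu\rangle$. Let $\nu_3$ be the vertical component of $\nu$. If $R$ is a constant and $y=R+h>0$, then $F$ is the \emph{profile} of the hypersurface
$$(p,e)\mapsto(w(p),y(p)e)\in\C\times\R^{n-1},\qquad e\in S^{n-2}.$$
For $n=2$ we keep only $e=1$. The letters $H$ and $A$ always refer to this hypersurface, so $H=H_\Sigma-(n-2)\nu_3/y$. Mean curvature flow preserves this form and any $\Gamma$-symmetry, and the profile moves by $\partial_tF=H\nu$. Both $H$ and the components of the normal of the hypersurface solve the linearized flow. Hence
\begin{equation}\label{eq-lin}
(\partial_t-\cL)H=0,\qquad(\partial_t-\cL)\nu_3=-(n-2)y^{-2}\nu_3,
\end{equation}
where $\cL=\Delta+(n-2)y^{-1}\nabla h\cdot\nabla+|A|^2$ and $\Delta$ is the Laplacian of the profile.

For a conformal immersion $(w,h)$ of a disc there is a smooth, nowhere zero pair $s=(s_1,s_2)$, unique up to sign, such that
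\begin{equation}\label{eq-spin}
w_z=s_1^2,\qquad w_{\bar z}=-\bar s_2^{\,2},\qquad h_z=s_1s_2.
\end{equation}
This is the spinor representation \cite{KS}. The metric is $|s|^4|dz|^2$ and $|s|^2\nu=(-2s_1\bar s_2,|s_1|^2-|s_2|^2)$. The equation $\Delta F=H_\Sigma\nu$ becomes $\bar\partial s=\frac14H_\Sigma|s|^2(-\bar s_2,\bar s_1)$, so
\begin{equation}\label{eq-dirac}
|\bar\partial s|=\tfrac14|H_\Sigma||s|^3.
\end{equation}
The pair $s=(z,\eps)$, $\eps\in\R$, gives the $\Gamma$-equivariant map
$$E_\eps(z)=\left(\tfrac13z^3-\eps^2\bar z,\ \eps\,\re z^2\right).$$
Here $E_1$ is Enneper's surface, $E_\eps(\eps z)=\eps^3E_1(z)$, and $E_0$ is a branched triple plane. Expanding $|E_\eps|^2$ shows that
\begin{equation}\label{eq-size}
\tfrac13|z|(|z|^2+\eps^2)\le|E_\eps(z)|\le|z|(|z|^2+\eps^2).
\end{equation}

The Jacobi operator of $E_1$ is
$$L=(1+|z|^2)^{-2}\left(4\partial\bar\partial+8(1+|z|^2)^{-2}\right).$$
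Its quadratic form is that of $\Delta+2$ on the round sphere minus a point, so it has index one. The curvature of $E_1$ tends to zero at infinity. Therefore the $L^2$ spectrum of $L$ consists of a subset of $(-\infty,0]$ and one simple eigenvalue $\mu>0$. The eigenfunction $\phi$ is positive, depends only on $|z|$, and decays exponentially in $|E_1|$ together with its derivatives. We normalize $\phi(0)=1$.

\begin{definition}
The \emph{models} $S_\ell$, $0\le\ell\le\infty$, are the cone $S_0=E_0|_{\C\setminus0}$, the surfaces $S_\ell=\ell E_1$ for $0<\ell<\infty$, and the plane $S_\infty(z)=(-\bar z,0)$. Let $L$ be the Jacobi operator of the model and $x$ its position vector. A solution of $\partial_\tau v=Lv$ is \emph{elementary} if $v=c\nu_3$, or if $0<\ell<\infty$ and $v=c\nu_3+ae^{\mu\tau/\ell^2}\phi$, with constants $a$ and $c$.
\end{definition}

\begin{lemma}\label{lem-liouville}
There is $\alpha\in(0,\frac14]$ with the following property. Let $v$ solve $\partial_\tau v=Lv$ on $S_\ell\times I$, be even in $z$, and satisfy $|v|\le C(1+|x|+\sqrt{|\tau|})^\alpha$. If $I=(-\infty,0]$, then $v$ is elementary. If $I$ is a compact interval, then $v$ is determined by its initial value.
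\end{lemma}

\begin{proof}
The metric of $S_0$ is $d\varrho^2+9\varrho^2d(\arg z)^2$, where $\varrho=|z|^3/3$. So on $S_0$ we have a uniformly parabolic equation in divergence form on $\R^2\setminus0$. Logarithmic cutoffs show that $v$ is a weak solution across the origin. The H\"older estimate of Nash and Moser \cite{Mo}, with some exponent $\alpha_0$, then forces an ancient $v$ to be constant if $\alpha<\alpha_0$. The same holds on $S_\infty$. We fix such an $\alpha\le\frac14$. On every model, uniqueness for the initial value problem follows from the usual energy estimate with a Gaussian weight.

It remains to treat ancient solutions on $S_1$. Take $\psi\in C_c^\infty$ with $\int\psi\phi=0$ and put $G(\sigma)=e^{\sigma L}L^2\psi$. The spectral theorem gives $\|G(\sigma)\|_2\le C\sigma^{-2}$. The energy estimate with weight $e^{|x|}$ gives $\|e^{|x|}G(\sigma)\|_2\le Ce^{C\sigma}$. Area grows quadratically, so splitting the integral at $|x|=C'\sigma$ with $C'$ large gives
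$$\int|G(\sigma)|(1+|x|+\sqrt\sigma)^\alpha\le C\sigma^{\alpha-1}\to0\qquad(\sigma\to\infty).$$
The integral $\int v(\tau-\sigma)G(\sigma)$ does not depend on $\sigma$, so it vanishes. At $\sigma=0$ this says that $\int\psi\,\partial_\tau^2v=0$. Thus $\partial_\tau^2v$ is a multiple of $\phi$ at each time. Since it solves the equation, it equals $a\mu^2e^{\mu\tau}\phi$ for a constant $a$.

Now $v-ae^{\mu\tau}\phi$ is affine in $\tau$, and by the growth bound it is independent of $\tau$. It is therefore an even Jacobi field of size $O(|z|^{3\alpha})$. The regular Jacobi field with Fourier mode $\pm k$ has radial part $|z|^k(k-\nu_3)$. This grows too fast for $k\ge2$, and $k=1$ is excluded by evenness. Only a multiple of $\nu_3$ is left.
\end{proof}

We also need a version of the interior estimates which applies to one sheet of an immersed flow.

\begin{lemma}\label{lem-graph}
There is $\theta=\theta(n)>0$ with the following property. Let a closed immersed hypersurface move by mean curvature for $0\le t\le t_1\le r^2$, with $|H|\le\theta/r$. Suppose that at $t=0$ a neighbourhood $W$ of $p$ is a graph of slope at most $\theta$ over the ball of radius $r$ in the tangent plane at $p$. Then
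$$|\nabla^kA|(p,t)\le C(n,k)\,t^{-(k+1)/2}.$$
If also $|\nabla^kA|\le\Lambda_kr^{-k-1}$ on $W$ at $t=0$ for all $k$, then $|\nabla^kA|(p,t)\le\Lambda_k'r^{-k-1}$, where $\Lambda_k'$ depends only on $n$, $k$ and the $\Lambda_i$.
\end{lemma}

\begin{proof}
Scale so that $r=1$. No point moves by more than $\theta$, and the volume form decreases. At each time, consider the image of $W$ in the ball of radius $\frac12$ about the image of $p$. It has no boundary there, it lies within $2\theta$ of the initial tangent plane, and its area is at most $1+C\theta$ times that of a flat disc. For small $\theta$, Allard's regularity theorem \cite{Al} shows that in a ball of radius $c(n)$ it is a multiplicity one graph with small $C^{1,1/2}$ norm.

By the height bound it is then a graph of slope at most one over a fixed ball in the initial tangent plane. The graph equation is uniformly parabolic. Its interior estimates \cite{EH} and its estimates up to the initial time \cite{LSU} give the two assertions.
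\end{proof}

\section{The Enneper neck}

In this section we choose the initial data and describe the flow for as long as $H$ is small.

Fix a smooth $\Gamma$-equivariant map $F_*:\Sigma\to\R^3$ and a point $p_0$ with these properties: $F_*$ is an immersion away from $p_0$, $F_*^{-1}(0)=\{p_0\}$, and $F_*=E_0(\xi)$ in an equivariant coordinate $\xi$ centred at $p_0$.

To construct it, take a sphere of revolution about the vertical axis which is flat near its poles $(0,0)$ and $(0,1)$. Pass to the triple cover branched at the poles. Near the upper pole use a cutoff to replace $E_0$ by $E_\eps$, with a small fixed $\eps$. For positive genus, take a connected sum there with a small $\Gamma$-symmetric surface whose handles lie along the axis.

Put $T_0=1/16$. Choose $f_0\in C_c^\infty([0,\infty))$, equal to $1$ near $0$, such that
$$\int_0^\infty f_0(\varrho)e^{-\varrho^2/4T_0}\varrho^{7/3}\,d\varrho<0.$$
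Let $f(\varrho,t)$ be the solution of $f_t=f_{\varrho\varrho}+\frac7{3\varrho}f_\varrho$ with initial value $f_0$ which is regular at $\varrho=0$. This is the radial heat equation in dimension $10/3$. So $f$ has Gaussian decay, and $f(0,t)$ is a positive multiple of $\int f_0e^{-\varrho^2/4t}\varrho^{7/3}d\varrho$. With $\varrho=|\xi|^3/3$ we conclude that
\begin{equation}\label{eq-sign}
f(\varrho,t)\,\re\xi^2\ \text{ is a bounded solution of the heat equation on }S_0,\qquad f(0,T_0)<0.
\end{equation}

The initial data depend on a small $\delta>0$ and on $b\in[-2,2]$. Put
$$\lambda_0=\delta^3,\qquad R=\delta^{-2}.$$
Start with $\delta^{-1}F_*$ and rescale $\xi$ so that this map equals $E_0(\xi)$ for $|\xi|\le c\delta^{-1/3}$. On that disc replace it by
$$\left(\tfrac13\xi^3-\delta^2f_0\,\bar\xi,\ \delta f_0\,\re\xi^2\right),\qquad f_0=f_0(|\xi|^3/3).$$
On a fixed disc around $p_0$ this equals $E_\delta$. Let $\chi$ be a fixed radial cutoff supported in that disc and equal to $1$ near $0$. Finally, move each point along the normal by
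$$b\,\mu^{-2}\delta\lambda_0^{2+\alpha}\chi(\xi)\phi(\xi/\delta).$$
The result is a $\Gamma$-equivariant immersion. Let $F(\cdot,t)$, $0\le t<T$, be the profile of the maximal flow of the corresponding hypersurface.

From now on, constants $C,c>0$ are independent of $\delta$, $b$ and $t$. We write $o(1)$ for a quantity that tends to zero with $\delta$, uniformly in everything else. We put
$$D=\{|\xi|\le1\}\subset\Sigma,\qquad d(p,t)=|F(p,t)-F(p_0,t)|.$$

We record three facts about $t=0$. They follow from the formulas above, from $L\phi=\mu\phi$ and the decay of $\phi$, and from $R^{-1}=o(1)\delta\lambda_0^\alpha$.
\begin{itemize}
\item[(I1)] $|H|\le C\delta$ on $\Sigma$. At points with $p\notin D$, the graph hypotheses of Lemma \ref{lem-graph} hold with $r=\frac14$ and uniform $\Lambda_k$.
\item[(I2)] For $|\xi|\le2$ we have $|\nabla^kA|\le C_k(d+\lambda_0)^{-k-1}$ and $|h-h(p_0)|\le C\delta d^{2/3}$.
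\item[(I3)] On a fixed neighbourhood of $p_0$ we have $|\nabla^kH|\le C_k\delta\lambda_0^\alpha(d+\lambda_0)^{-k}$. In the coordinate $\xi/\delta$, locally smoothly as $\delta\to0$,
$$\lambda_0^{-1}F\to E_1,\qquad\delta^{-1}\lambda_0^{-\alpha}H-b\mu^{-1}\phi\to0.$$
\end{itemize}

By symmetry, $F(p_0,t)$ stays on the vertical axis and $\nu_3(p_0,t)=-1$. Near $p_0$ the profile is a graph $h=h(w)$. Let $\kappa(t)=h_{ww}(0)$, a real number which depends smoothly on $t$. For $E_\eps$ it equals $\eps^{-3}$. Put $\lambda(t)=1/\kappa(t)$.

We will work under the assumption
\begin{equation}\label{eq-A}
t_1<T,\qquad t_1\le T_0,\qquad|H|\le\sqrt\delta\ \text{ on }\Sigma\times[0,t_1].
\end{equation}
It implies that each point moves by $o(1)$, that $y\ge R/2$, and that $H_\Sigma=o(1)$.

\begin{lemma}\label{lem-neck}
Assume \eqref{eq-A}, with $\delta$ small. For every $t\in[0,t_1]$ there are an equivariant conformal coordinate $z$, $|z|<3$, centred at $p_0$, and a positive number $\eps=\eps(t)=o(1)$, such that the following hold.
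\begin{itemize}
\item[(a)] $D\subset\{|z|\le\frac32\}$. In \eqref{eq-spin}, $s_1$ is odd, $s_2$ is even, $s(0)=(0,\eps)$, and
$$|s-(z,\eps)|\le o(1)(|z|+\eps)\qquad\text{for }|z|\le2.$$
\item[(b)] If $t,t'\in[0,t_1]$ and $|t-t'|\le\eps(t)^3$, then $\eps(t')\ge c\eps(t)$.
\item[(c)] $|\nabla^kA|\le C_k(d+\eps^3)^{-k-1}$ on $D$, and $|\nabla^kA|\le C_k$ outside $D$.
\item[(d)] $\lambda(t)=(1+o(1))\eps(t)^3$ and $\lambda(0)=(1+o(1))\lambda_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove (a), (b) and (c) for a real $\eps\ne0$, with $|\eps|$ in the bounds. The sign is settled at the end.

The bounds outside $D$ follow from (I1) and Lemma \ref{lem-graph}. By interpolation, $\nabla H=o(1)$ for $2\le|\xi|\le4$, so on this annulus $F(\cdot,t)$ is $C^1$ close to $E_0$. Therefore $\Omega=\{|\xi|<4,\ |w|<9\}$ is a $\Gamma$-invariant disc. Its part $\{4<|w|<9\}$ is a three-sheeted graph of small slope. Map $\Omega$ conformally and equivariantly onto $\{|z|<3\}$, preserving orientation and with $z(p_0)=0$. Let $X(z)$ be the resulting parametrization.

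Consider any sequence of such maps with $\delta\to0$. In the flat metric of the disc, $|X|\le10$ and $|\Delta X|\le o(1)|\nabla X|^2$. It follows that $\nabla X$ is locally bounded. Otherwise, for some $a<3$, rescaling at a maximum point of $(a-|z|)|\nabla X|$ would give a bounded nonconstant harmonic map on $\C$. By \eqref{eq-dirac}, $s$ is locally bounded in $C^{1/2}$, and a subsequence converges locally uniformly to a holomorphic pair $s^\infty$. Since $h\to0$, we have $s_1^\infty s_2^\infty=0$.

For $4<a<9$, the modulus of the ring $\{a<|w|<9\}$ is bounded below. Gr\"otzsch's theorem then confines $\{|w|\le a\}$ to a disc $|z|\le3-c(a)$. Near $|z|=3$ we therefore have $\nu_3>0$, so $|s_1^\infty|\ge|s_2^\infty|$ there, and hence $s_2^\infty\equiv0$. The limit $w^\infty$ is thus a proper holomorphic map of degree three onto $\{|w|<9\}$.

This map has two critical points, counted with multiplicity, and its derivative is a square. So it has one double critical point, which is the origin because $w^\infty$ is odd. By equivariance $w^\infty=\pm z^3/3$. After changing the signs of $z$ and $s$ if necessary, we have shown that $s=(z,0)+o(1)$ on compact subsets of the disc. This also gives $D\subset\{|z|\le\frac32\}$ and $\{|z|\le\frac12\}\subset D$.

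Equivariance and \eqref{eq-spin} give $s(-z)=\pm(-s_1(z),s_2(z))$ and $\bar s(\bar z)=\pm s(z)$. Both signs are $+$, since $s$ is close to $(z,0)$. Hence $s(0)=(0,\eps)$ with $\eps$ real, and $\eps\ne0$ because $X$ is an immersion.

Put $\sigma=s-(z,\eps)$. By \eqref{eq-dirac} and the H\"older bound, $|\bar\partial\sigma|\le o(1)(|\eps|+|z|^{1/2})$ for $|z|\le\frac52$. Since $\sigma(0)=0$, the Cauchy--Pompeiu formula reads
$$\sigma(z)=\frac z{2\pi i}\oint_{|\zeta|=5/2}\frac{\sigma(\zeta)\,d\zeta}{\zeta(\zeta-z)}-\frac z\pi\iint_{|\zeta|<5/2}\frac{\bar\partial\sigma(\zeta)}{\zeta(\zeta-z)}.$$
For $|z|\le2$ it gives $|\sigma|\le o(1)\left(|z|+|\eps||z|\log(4/|z|)\right)$, which proves (a).

Inserting (a) in \eqref{eq-spin} and integrating along rays, we get
\begin{equation}\label{eq-close}
\begin{aligned}
|dX-dE_\eps|&\le o(1)(|z|^2+\eps^2),\\
|X-X(0)-E_\eps|&\le o(1)|z|(|z|^2+\eps^2).
\end{aligned}
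\end{equation}
By \eqref{eq-size}, $d$ is comparable to $|z|(|z|^2+\eps^2)$. On $D$ we obtain
\begin{equation}\label{eq-height}
|h-h(p_0)|\le C|\eps|d^{2/3}+o(1)d.
\end{equation}

At time $t$, the point $z=\eps(t)$ satisfies
\begin{equation}\label{eq-point}
|h-h(p_0)|\ge\tfrac12|\eps(t)|^3,\qquad d\le2|\eps(t)|^3,
\end{equation}
with room to spare. Since the speed is $o(1)$, the same point of $\Sigma$ satisfies \eqref{eq-point} at time $t'$ when $|t-t'|\le|\eps(t)|^3$. Comparing with \eqref{eq-height} at time $t'$ gives (b). Comparing \eqref{eq-point} at $t=0$ with (I2) gives $|\eps(0)|\le C\delta$.

Let $\rho=d+|\eps|^3$, which is comparable to $(|z|+|\eps|)^3$. By \eqref{eq-close}, each point of $D$ has, at each time, a neighbourhood which is a graph of slope at most $\theta$ over a ball of radius $c\rho$. As $y\ge R/2$, this holds for the hypersurface as well as for its profile. Moreover,
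$$\rho(p,t')\ge c\rho(p,t)\qquad\text{when }|t-t'|\le\rho(p,t)^2/4.$$
This follows from the speed bound if $d(p,t)\ge|\eps(t)|^3$, and from (b) otherwise. Now apply Lemma \ref{lem-graph} with $r=c\rho(p,t)$, starting at time $t-r^2$. If $t<r^2$, start at time $0$ and use (I2) together with $|\eps(0)|\le C\delta$. This proves (c).

By (c) and \eqref{eq-close}, $\eps^{-3}(X(\eps z)-X(0))$ is $C^2$ close to $E_1$ near the origin. Hence $\kappa\eps^3=1+o(1)$. In particular the continuous function $\kappa$ never vanishes. By (I3), $\kappa(0)\lambda_0=1+o(1)$. So $\kappa>0$ and $\eps>0$ on $[0,t_1]$, and (d) follows.
\end{proof}

\section{Blow up argument}

We now prove Theorem \ref{thm-main}. Vertical translation of the neck contributes a multiple of $\nu_3$ to $H$, so we measure $H$ modulo this function. For $0<r\le\frac14$ put
\begin{align*}
P(t,r)&=\{(p,t'):\ p\in D,\ \ d(p,t')\le r,\ \ \max(0,t-r^2)\le t'\le t\},\\
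\omega(t,r)&=\sup_{P(t,r)}|H+H(p_0,t)\nu_3|,
\end{align*}
and
$$N(t_1)=\sup_{t\le t_1,\ 0<r\le1/4}r^{-\alpha}\omega(t,r),\qquad m(t_1)=\sup_{\Sigma\times[0,t_1]}|H|.$$
Under \eqref{eq-A}, $N(t_1)$ is finite. Indeed, the flow is smooth, $d>0$ on $D\setminus\{p_0\}$, and $H+H(p_0,t)\nu_3$ vanishes at $(p_0,t)$.

\begin{lemma}\label{lem-limit}
Take flows with $\delta_j\to0$ which satisfy \eqref{eq-A} on $[0,t_j]$. Let $r_j\to0$ and $K_j\ge N(t_j)+m(t_j)+\delta_j$. For $-t_j/r_j^2\le\tau\le0$ and $t=t_j+r_j^2\tau$ put
$$F_j(\cdot,\tau)=\frac{F(\cdot,t)-F(p_0,t_j)}{r_j},\qquad v_j(\cdot,\tau)=\frac{H(\cdot,t)+H(p_0,t_j)\nu_3(\cdot,t)}{K_jr_j^\alpha}.$$
Along a subsequence, $\lambda(t_j)/r_j\to\ell\in[0,\infty]$, the flows $F_j$ converge locally smoothly to the static model $S_\ell$, and the $v_j$ converge locally smoothly to an elementary solution $v$ with $|v(x,0)|\le|x|^\alpha$.
\end{lemma}

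\begin{proof}
Let $z$ and $\eps$ be given by Lemma \ref{lem-neck} at time $t_j$. Label the points of $\Sigma$ near $p_0$ by
$$\zeta=z/r_j^{1/3}\ \ (\ell=0),\qquad\zeta=z/\eps\ \ (0<\ell<\infty),\qquad\zeta=z\eps^2/r_j\ \ (\ell=\infty).$$
By \eqref{eq-close}, $F_j(\cdot,0)\to S_\ell$ locally in $C^1$.

On compact subsets of $S_\ell$ and for bounded $\tau$, the ratio $(d+\eps^3)/r_j$ is bounded below. For $\ell=0$ this follows from the speed bound, and for $\ell>0$ from Lemma \ref{lem-neck}(b). So all derivatives of the rescaled curvature are locally bounded. As $\zeta$ is conformal at $\tau=0$, the convergence is smooth at that time. The rescaled speed tends to zero, and by interpolation so do its derivatives. Hence $F_j\to S_\ell$ smoothly in space and time.

By the definition of $N$, we have $|v_j|\le\Lambda^\alpha$ on $P(t_j,\Lambda r_j)$ for $0<\Lambda\le1/(4r_j)$. By \eqref{eq-lin}, $v_j$ solves the rescaled linear equation, with a source that tends to zero smoothly. The coefficients converge to those of $\partial_\tau-L$, and $v_j$ is even. If $t_j/r_j^2\to\infty$, interior estimates and Lemma \ref{lem-liouville} finish the proof.

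Suppose that $t_j/r_j^2$ is bounded. At the initial time,
$$v_j=\frac{H(\cdot,0)+H(p_0,0)\nu_3}{K_jr_j^\alpha}+k_j\nu_3,\qquad k_j=\frac{H(p_0,t_j)-H(p_0,0)}{K_jr_j^\alpha}.$$
The constants $k_j$ are bounded, by the definition of $N$. Lemma \ref{lem-neck}(b) and (d) show that $\lambda_0/r_j\to\ell$ when $\ell$ is $0$ or $\infty$. For the other values of $\ell$, this follows from the convergence of $F_j$ to a static surface.

We estimate the first term by (I2) and (I3), locally and with all derivatives. If $\ell=0$, it is $O((\lambda_0/r_j)^\alpha)$. If $\ell=\infty$, it is $O((r_j/\lambda_0)^{1-\alpha})$, because it vanishes at $p_0$. If $0<\ell<\infty$, it subconverges to a combination of $\phi$ and $\nu_3$. In each case the limiting initial value is that of an elementary solution. Parabolic estimates up to the initial time and the uniqueness in Lemma \ref{lem-liouville} finish the proof.

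If $t_j/r_j^2\to0$, the limiting interval is a single time. The convergence then includes the time derivatives, which are computed from the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The unstable mode is detected by the acceleration of the centre of the neck. Put
$$Q(t)=\delta^{-1}\lambda(t)^{2-\alpha}\,\partial_tH(p_0,t).$$
By \eqref{eq-lin} and (I3), $Q(0)=b+o(1)$. We call $t_1$ \emph{admissible} if \eqref{eq-A} holds and $|Q|\le1$ on $[0,t_1]$. In the four claims below, $\delta$ is sufficiently small.

\begin{claim}\label{cl-holder}
If $t_1$ is admissible, then $N(t_1)\le C_1(m(t_1)+\delta)$.
\end{claim}

\begin{proof}
Otherwise there are flows with $\delta_j\to0$ and admissible times at which $N/(m+\delta_j)\to\infty$. Let $K_j$ be the value of $N+m+\delta_j$ at these times. Choose $t_j$, no later than the admissible time, and $r_j$ such that
\begin{equation}\label{eq-big}
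\omega(t_j,r_j)\ge\tfrac14K_jr_j^\alpha.
\end{equation}
Since $\omega\le2m$, we have $r_j\to0$. Apply Lemma \ref{lem-limit}.

If $0<\ell<\infty$, the bound on $Q$ gives
$$|\partial_\tau v_j(p_0,0)|\le(r_j/\lambda(t_j))^{2-\alpha}\,\delta_j/K_j\to0.$$
So $v$ has no $\phi$ term, and in all cases $v=c\nu_3$. Since $|v(x,0)|\le|x|^\alpha$ and $|\nu_3|\to1$ at the centre, $v=0$. If $\ell>0$, then $v_j\to0$ uniformly on $P(t_j,r_j)$, which contradicts \eqref{eq-big}.

Let $\ell=0$ and fix $\vartheta\in(0,1)$. Then $v_j\to0$ uniformly on the part of $P(t_j,r_j)$ where $d\ge\vartheta r_j$. At each time, the definition of $N$ gives a constant $k$ with $|v_j-k\nu_3|\le\vartheta^\alpha$ on $\{d\le\vartheta r_j\}$. At a point with $d=\vartheta r_j$ we have $v_j\to0$ and $\nu_3\to1$, so $|k|\le\vartheta^\alpha+o(1)$. Therefore $|v_j|\le2\vartheta^\alpha+o(1)$ on $P(t_j,r_j)$. For small $\vartheta$ this again contradicts \eqref{eq-big}.
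\end{proof}

\begin{claim}\label{cl-sup}
If $t_1$ is admissible, then $m(t_1)+N(t_1)\le C_2\delta$.
\end{claim}

\begin{proof}
Fix $\vartheta\le\frac14$ with $2C_1\vartheta^\alpha\le\frac14$. Let $0\le t'\le t''\le t_1$ and $t''-t'\le\vartheta^2$. On $P(t'',\vartheta)$, Claim \ref{cl-holder} gives
$$|H|\le|H(p_0,t')|+2N(t'')\vartheta^\alpha\le m(t')+\tfrac14(m(t'')+\delta).$$
On the rest of $\Sigma\times[t',t'']$ we have $|A|^2\le C\vartheta^{-2}$, by Lemma \ref{lem-neck}(c). If $t''-t'\le c\vartheta^2$, the maximum principle for \eqref{eq-lin} yields
$$m(t'')\le2m(t')+\tfrac12(m(t'')+\delta),$$
that is, $m(t'')\le4m(t')+\delta$. A fixed number of such steps covers $[0,t_1]$, and $m(0)\le C\delta$. This bounds $m(t_1)$, and Claim \ref{cl-holder} then bounds $N(t_1)$.
\end{proof}

\begin{claim}\label{cl-exit}
If $t_1$ is admissible and $|Q(t_1)|=1$, then $Q(t_1)Q'(t_1)>0$.
\end{claim}

\begin{proof}
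Suppose that this fails at times $t_j$, with $\delta_j\to0$. Apply Lemma \ref{lem-limit} with $r_j=\lambda(t_j)$ and $K_j=(C_2+1)\delta_j$. Then $\ell=1$ and $v=c\nu_3+ae^{\mu\tau}\phi$. We have
$$Q(t_j+r_j^2\tau)=(C_2+1)\left(\lambda(t_j+r_j^2\tau)/r_j\right)^{2-\alpha}\partial_\tau v_j(p_0,\tau).$$
The right side converges, with its $\tau$ derivative, to $(C_2+1)a\mu e^{\mu\tau}$. Since $|Q(t_j)|=1$, we get $r_j^2Q(t_j)Q'(t_j)\to\mu>0$, a contradiction.
\end{proof}

\begin{claim}\label{cl-time}
The time $T_0$ is not admissible.
\end{claim}

\begin{proof}
Suppose that it is, along a sequence $\delta\to0$. By Claim \ref{cl-sup}, $|H|+|H_\Sigma|\le C\delta$. Hence $|h|\le C\delta$ for $|\xi|\le c\delta^{-1/3}$ and $t\le T_0$. By Lemma \ref{lem-neck}(c) and interpolation, the flows converge in the coordinate $\xi$ to the static cone, locally smoothly on $(\C\setminus0)\times[0,T_0]$. The height satisfies
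$$\partial_th=\Delta h-(n-2)\nu_3^2/y,$$
and $1/y\le2\delta^2$. So a subsequence of $h/\delta$ converges to a bounded solution $u$ of the heat equation on $S_0$, with initial value $f_0\,\re\xi^2$. By \eqref{eq-sign} and Lemma \ref{lem-liouville},
\begin{equation}\label{eq-u}
u=f(\varrho,t)\,\re\xi^2.
\end{equation}

Now use the conformal coordinate $z$ at time $T_0$. For $|z|\le2$, both $h$ and $h_{z\bar z}$ are $O(\delta)$. So $s_1s_2=h_z=O(\delta)$ on the circle $|z|=\frac32$, where $|s_1|\ge1$. Thus $s_2=O(\delta)$ on that circle. Inside it, $\bar\partial s_2=O(\delta)$ by \eqref{eq-dirac}. It follows that $s_2/\delta$ is bounded in $C^{1/2}$ on $|z|\le1$. A subsequence converges to a H\"older function $q$, and
$$q(0)=\lim\eps(T_0)/\delta\ge0.$$
Since $s_1\to z$, we have $h_z/\delta\to zq(z)$. Hence the limit of $h/\delta$ at time $T_0$ is
\begin{equation}\label{eq-u2}
\mathrm{const}+q(0)\,\re z^2+O(|z|^{5/2}).
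\end{equation}

On a compact annulus in $\{0<|\xi|<1\}$ we have $z^3-\xi^3\to0$, so $z/\xi$ is close to a cube root of unity. By equivariance $z$ is real where $\xi$ is real, so this root is $1$. Comparing \eqref{eq-u} and \eqref{eq-u2} gives $f(0,T_0)=q(0)\ge0$. This contradicts \eqref{eq-sign}.
\end{proof}

Fix $\delta$ so small that the claims hold and $C_2\delta<\min(\sqrt\delta,\eta)$. Since $Q(0)=b+o(1)$ is continuous in $b$, there is an interval $[b_-,b_+]\subset[-2,2]$ such that $Q(0)=\pm1$ at $b_\pm$ and $|Q(0)|<1$ in its interior.

Let $I_\pm$ be the set of $b\in[b_-,b_+]$ for which there is an admissible $t_1<T_0$ with $|Q|<1$ on $[0,t_1)$ and $Q(t_1)=\pm1$. These sets are disjoint, and $b_\pm\in I_\pm$. At such a time $t_1$, the bound on $H$ in \eqref{eq-A} is strict by Claim \ref{cl-sup}, and $Q$ crosses $\pm1$ transversally by Claim \ref{cl-exit}. The flow depends smoothly on $b$ on compact subintervals of its existence interval. So $I_+$ and $I_-$ are relatively open, and some $b\in[b_-,b_+]$ belongs to neither.

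For this $b$, consider the inequalities $|H|<\sqrt\delta$ and $|Q|<1$, which hold at $t=0$. If one of them failed before $\min(T,T_0)$, the first time of failure would be admissible. By Claim \ref{cl-sup} it would be the inequality for $Q$ that fails, and then $b\in I_+\cup I_-$. So every $t_1<\min(T,T_0)$ is admissible.

If $T>T_0$, then $T_0$ is admissible by continuity, contrary to Claim \ref{cl-time}. Hence $T\le T_0<1$. By Claim \ref{cl-sup}, $|H|\le C_2\delta<\eta$ on $[0,T)$.
\end{proof}

\section{The volume form and the singularity model}

Hamilton observed that at a singular time of a three-dimensional Ricci flow the volume form has to degenerate somewhere (see \cite{Se}). For mean curvature flow, $\partial_t\,d\mathrm{vol}=-H^2d\mathrm{vol}$. Theorem \ref{thm-main} therefore shows that the corresponding statement fails already for surfaces.

\begin{corollary}
For every $n\ge2$ and $\eta>0$ there is a closed immersed mean curvature flow in $\R^{n+1}$ with
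$$e^{-\eta^2}d\mathrm{vol}_0\le d\mathrm{vol}_t\le d\mathrm{vol}_0$$
at every point, for all times up to its first singular time.
\end{corollary}

We end by identifying the singularity. We state the result for the profile, which for $n=2$ is the flow itself.

\begin{theorem}
For the flow constructed above, let $x_0=\lim_{t\to T}F(p_0,t)$.
\begin{itemize}
\item[(i)] The curvature stays bounded outside every neighbourhood of $x_0$, and $|A|(p_0,t)\ge c/(T-t)$. In particular the singularity is of type II.
\item[(ii)] As $t\to T$, the surfaces $\lambda(t)^{-1}(F(\cdot,t)-F(p_0,t))$ converge locally smoothly, after reparametrization, to Enneper's surface $E_1$.
\item[(iii)] The tangent flow at $(x_0,T)$ is the static horizontal plane with multiplicity three.
\end{itemize}
\end{theorem}

\begin{proof}
The limit $x_0$ exists because the speed is bounded. Lemma \ref{lem-neck} holds for all $t<T$, and its part (c) gives the first assertion of (i). Since $\max|A|\to\infty$ as $t\to T$, it also gives $\eps(t)\to0$. By part (b) this forces $\eps(t)^3\le T-t$. Then (d) gives $|A|(p_0,t)\ge c/(T-t)$.

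Take $t_j\to T$ and $r_j\to0$ with $r_j\ge c\eps(t_j)^3$. The spinor of $r_j^{-1}(F(\cdot,t_j)-F(p_0,t_j))$ in the coordinate $\zeta=z/r_j^{1/3}$ is $r_j^{-1/3}s(r_j^{1/3}\zeta)$. By Lemma \ref{lem-neck}(a) it is bounded by $C(1+|\zeta|)$. By \eqref{eq-dirac} it subconverges to an entire holomorphic pair. Parity and linear growth show that the limit is $(a\zeta,e)$, where $a$ is real and close to $1$ and $e=\lim\eps(t_j)/r_j^{1/3}$.

The limiting surface is thus $a^{-1}E_e(a\zeta)$. No other sheets contribute, because $F_*^{-1}(0)=\{p_0\}$ and points move by $o(1)$.

If $r_j=\lambda(t_j)$, then $e>0$ and the convergence is smooth by Lemma \ref{lem-neck}(c). The limit has $\kappa=1$, so it is $E_1$ up to reparametrization. This proves (ii).

If $r_j^2$ is a fixed multiple of $T-t_j$, then $e=0$, and $|F(p_0,t_j)-x_0|=O(r_j^2)$. The limit is a triple plane through the origin, which proves (iii).
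\end{proof}

By the theorem of Bamler and Kleiner \cite{BK}, a tangent flow of a closed embedded surface in $\R^3$ has multiplicity one. In our example a single immersed disc produces multiplicity three, by forming a branch point.

\end{document}
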